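\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Cy}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{On the nonlinear Schr\"odinger equation down to the scaling exponent: the cases of the solid cylinder and of the disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the cubic Schr\"odinger equation on a solid circular cylinder of $\R^3$, with Dirichlet conditions, is locally well-posed in $H^s$ for $s>\frac12$, and that so is the quintic equation on the disk. No symmetry is assumed on the data. The previously known ranges were $s>1$ and $s>\frac34$ respectively, and $\frac12$ is the scaling exponent, which cannot be lowered. All higher odd powers are also treated down to their scaling exponent. The results follow from sharp multilinear Strichartz estimates. To obtain them, we group the eigenfunctions of the disk by the radius of their caustic. Each group evolves like a one-dimensional Schr\"odinger wave, to which decoupling applies, and an inequality at fixed time then limits the concentration of the full solution.
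\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^d$ be a bounded domain, let $\Delta$ be its Dirichlet Laplacian, and let $H^s$ be the domain of $(-\Delta)^{s/2}$. For an integer $\kappa\ge1$, we consider
\begin{equation}\label{nls}
i\partial_tu+\Delta u=\pm|u|^{2\kappa}u,\qquad u(0)=f\in H^s .
\end{equation}

\begin{definition}
The \emph{scaling exponent} of \eqref{nls} is $s_c=\frac d2-\frac1\kappa$. The equation is \emph{smoothly well-posed} in $H^s$ if, for every ball of $H^s$, there are $T>0$ and a Banach space $X_T\hookrightarrow C([-T,T];H^s)$ such that each $f$ in the ball gives a unique solution $u\in X_T$, and $f\mapsto u$ is Lipschitz and $C^\infty$.
\end{definition}

On $\R^d$ and on rectangular boxes of dimension $d\ge2$, the local theory reaches every $s>s_c$ \cite{CW,Bo,BD}. How the geometry changes this threshold is a central question of the subject, see the survey \cite{Ge}. On a bounded domain with curved boundary, a wave of frequency $N$ is reflected at least about $N$ times per unit of time, and it forms caustics. The available estimates are proved on time intervals of length at most $1/N$ and then added up, which stops short of $s_c$. To our knowledge, the optimal threshold for general data has not been published for any such domain in dimension three, nor for the quintic equation on any such domain in the plane. We determine it for two classical examples.

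\subsection{Results for the cylinder and the disk}

Let $\D\subset\R^2$ be the unit disk and $\Cy=\D\times(0,H)\subset\R^3$, where $H>0$ is arbitrary. The cubic equation on $\Cy$ is the Gross--Pitaevskii model of a condensate in a cylindrical box trap \cite{Ga}. Throughout the paper,
\begin{equation}\label{cases}
\Omega=\Cy\ \text{ and }\ \kappa\ge1,\qquad\text{or}\qquad\Omega=\D\ \text{ and }\ \kappa\ge2 .
\end{equation}

\begin{theorem}\label{main}
Assume \eqref{cases}.
\begin{itemize}
\item If $s_c<s<2$, equation \eqref{nls} is smoothly well-posed in $H^s$.
\item If $0\le s<s_c$ and $0<T\le1$, its flow has no extension of class $C^{2\kappa+1}$ from a neighbourhood of $0$ in $H^s$ to $C([0,T];H^s)$.
\end{itemize}
\end{theorem}

The only odd power missing from \eqref{cases} is the cubic one on the disk, and for it the first statement is false: $s_c=0$, whereas whispering gallery modes cause instability for $s<\frac13$ \cite{BGT03}. We do not treat the endpoint $s=s_c$.

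\begin{corollary}\label{global}
The defocusing cubic equation on $\Cy$ has a global flow on $H^s$ for $1\le s<2$, which is smooth, and Lipschitz on bounded sets for bounded times. This includes the energy space.
\end{corollary}

These statements rest on an estimate for the linear flow. We say that $f$ has \emph{frequency at most $N$} if $1_{[0,N]}(\sqrt{-\Delta})f=f$.

\begin{theorem}\label{multi}
Assume \eqref{cases}. For $0\le i\le\kappa$, let $f_i$ have frequency at most $N_i\ge1$, and let $D_i$ be either the identity or $N_i^{-1}\partial$, with $\partial$ a first order Cartesian derivative. For every $\eps>0$,\footnote{We write $A\lesssim B$ or $A=O(B)$ for $|A|\le CB$, and $A\simeq B$ for a two-sided bound. Constants may depend on $H$, $\kappa$, $\eps$ and other fixed exponents, but never on frequencies or scales. The value of $\eps$ may change from line to line, and $\langle x\rangle=(1+x^2)^{1/2}$.}
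\begin{equation}\label{eq:multi}
\Big\|\prod_{i=0}^\kappa D_ie^{it\Delta}f_i\Big\|_{L^2([0,1]\times\Omega)}\lesssim(N_1\cdots N_\kappa)^{s_c+\eps}\prod_{i=0}^\kappa\|f_i\|_{L^2}.
\end{equation}
\end{theorem}

The right-hand side does not involve $N_0$. Taking equal factors and interpolating with the $L^\infty$ bound, one obtains, for $f$ of frequency at most $N$,
\[
\|e^{it\Delta}f\|_{L^r([0,1]\times\Omega)}\lesssim N^{\frac d2-\frac{d+2}r+\eps}\|f\|_{L^2},
\]
for $r\ge4$ on the cylinder and $r\ge6$ on the disk. Up to $\eps$, this is the exponent of $\R^d$.

\subsection{Joint eigenfunctions and their caustics}\label{sec:joint}

On the disk, $\Delta$ commutes with rotations. For $p=(n,k)$ with $n\ge0$ and $k\ge1$, let $\lambda_p>2$ be the $k$th positive zero of the Bessel function $J_n$, and set
\[
\phi_p=\frac{J_n(\lambda_pr)\,e^{in\theta}}{\sqrt\pi\,|J_n'(\lambda_p)|},\qquad\mu_p=\frac n{\lambda_p}\in[0,1),\qquad w_p=(1-\mu_p^2)^{-1/2}.
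\]
The $\phi_p$, together with the mirror images of those with $n\geq1$, form an orthonormal basis. The function $\phi_p$ is carried by the billiard rays tangent to the circle of radius $\mu_p$, which is its \emph{caustic}. The number $w_p$ is large when these rays graze the boundary.

On the cylinder, we extend functions oddly to $z\in\T_H=\R/2H\Z$. Then $e^{it\Delta}f$ is the sum of a function
\begin{equation}\label{sol}
u=\sum_{p,\zeta}c_{p,\zeta}\,e^{-it(\lambda_p^2+\zeta^2)}e^{i\zeta z}\phi_p(x),\qquad\zeta\in\tfrac\pi H\Z,\quad\|c\|_{\ell^2}\lesssim\|f\|_{L^2},
\end{equation}
and of the mirror image of another such function. We treat both domains together, with the convention that \emph{$z$ and $\zeta$ are to be erased in the case of the disk}. We put
\[
q=\frac{d+1}{d-1},
\]
so that $q=2$ for the cylinder and $q=3$ for the disk.

\subsection{Earlier results}

On an arbitrary closed manifold, Burq, G\'erard and Tzvetkov \cite{BGT04} proved local well-posedness for $s>\frac d2-\frac1{2\kappa}$. Better results are known in geometries with an explicit or clustered spectrum: tori \cite{Bo,BD}, spheres and Zoll surfaces \cite{BGT05a,BGT05b}, and products of spheres and tori \cite{BGT05b,Zh}. In particular, \cite{BGT05b} treats the cubic equation for $s>\frac12$ on $S^3$ and for $s>\frac34$ on $S^2\times S^1$.

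In the presence of a boundary, Strichartz estimates with loss were obtained by Anton \cite{An1} and by Blair, Smith and Sogge \cite{BSS08,BSS12}. In the cases \eqref{cases}, the estimates of \cite{BSS12} give the same range $s>\frac d2-\frac1{2\kappa}$. This is $s>1$ for the cubic equation on $\Cy$, and $s>\frac34$ for the quintic equation on $\D$. Jiang \cite{Ji} treated the cubic equation on surfaces with boundary for $s>\frac23$.

For smooth bounded domains of $\R^3$, Planchon \cite{Pl} proved the bilinear estimate with $N_1$ in place of our $N_1^{1/2+\eps}$, and deduced global well-posedness of the defocusing cubic equation for $s>1$. Ivanovici \cite{Iv} obtained global existence and uniqueness in the energy space for a model strictly convex boundary, by a Yudovich argument, which does not give a Lipschitz flow. The range $s>\frac12$ was reached by Anton \cite{An2} for \emph{radial} data in the ball. She also showed that the corresponding bilinear estimate fails there for non-radial data. Theorem \ref{multi} therefore distinguishes the cylinder from the ball.

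\subsection{Ingredients of the proof}

The main step, Proposition \ref{mass}, says that a solution is on average no more concentrated than a measure spread on a hypersurface, whatever its frequency. There are three ingredients.

\begin{enumerate}
\item We sort the eigenfunctions of frequency about $N$ into \emph{sectors}, in which $\mu_p$ varies by $O(w_p/N)$. This scale is the spacing of caustics in a short spectral window, which Chabert and Colin de Verdi\`ere \cite{CC} used to bound spectral projectors in $L^\infty$.

\item A sector lies along a line of the lattice $\Z^2$, and on it $\lambda_p$ is nearly affine in $p$. The decoupling theorem of Bourgain and Demeter \cite{BD} then gives an almost lossless $L^{2q}$ estimate. We use their averaging argument for irrational tori and, near the boundary, an iteration in the manner of Pramanik and Seeger \cite{PS}.

\item A change of variables in Fourier space, of the kind used by Ruzhansky and Sugimoto \cite{RS}, turns the caustic radius $\mu$ and the distance $\sigma$ along the rays into Cartesian coordinates. For each $\mu$, a square of side $\delta$ is essentially influenced only by boundedly many $\sigma$-intervals of length about $\delta$. This holds uniformly at the caustics, the centre and the boundary.
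\end{enumerate}

Theorem \ref{main} is deduced from Theorem \ref{multi} by the method of \cite{Bo,BGT05a}, with estimates on gradients to handle the boundary as in \cite{An2}.

\section{Concentration of linear solutions}

\subsection{Preliminary results}

\subsubsection{Distribution of the caustics}

Let $g(\mu)=\frac1\pi\big(\sqrt{1-\mu^2}-\mu\arccos\mu\big)$ on $[0,1]$. With $w(\mu)=(1-\mu^2)^{-1/2}$, one has
\begin{equation}\label{g}
g\simeq w(\mu)^{-3},\qquad-g'\simeq w(\mu)^{-1},\qquad g''=\frac{w(\mu)}\pi,\qquad g-\mu g'=\frac1{\pi w(\mu)}.
\end{equation}
The Bohr--Sommerfeld rule holds in the following uniform form (Appendix \ref{app:bessel}):
\begin{equation}\label{BS}
0<\lambda_p\,g(\mu_p)-\big(k-\tfrac14\big)<w_p^3/\lambda_p .
\end{equation}
In particular $\lambda_pg(\mu_p)>\frac34$, so that $w_p^3\lesssim\lambda_p$.

For dyadic $N\ge2$ and an integer $j\ge1$, define the \emph{sector}
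\[
\Sigma_{N,j}=\{p:\ N\le\lambda_p<2N,\ \ j-1<Ng(\mu_p)\le j\}.
\]
On it $Ng(\mu_p)>\frac38$, hence $Ng(\mu_p)\simeq j$. Setting $w=(N/j)^{1/3}$, we get from \eqref{g}
\begin{equation}\label{width}
w_p\simeq w,\qquad|\mu_p-\mu_{p'}|\lesssim w/N\qquad(p,p'\in\Sigma_{N,j}).
\end{equation}
Fix a large absolute constant $w_*$. A nonempty sector is \emph{grazing} if $w\ge w_*$, and \emph{transversal} otherwise. In a grazing sector, $N$ is large and all the $\mu_p$ are close to $1$. In each sector we choose one element, and call $\mu_0$ its caustic radius.

\begin{lemma}\label{line}
For each sector there is $v\in\R^2$ with $|v|\simeq1$ such that its elements satisfy $p=\lambda_pv+O(1)$ in the transversal case, and $p=nv+O(1)$ in the grazing case.
\end{lemma}

\begin{proof}
By \eqref{BS}, $p=\lambda_p(\mu_p,g(\mu_p))+O(1)$. In the transversal case, take $v=(\mu_0,g(\mu_0))$ and use \eqref{width}. In the grazing case, take $v=(1,g(\mu_0)/\mu_0)$, and use \eqref{width} together with $(g/\mu)'=O(1/w)$.
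\end{proof}

\subsubsection{Exponential sums over a sector}

For a finite set $X$ of pairs $(p,\zeta)$, let $K(X)$ be the best constant in
\[
\Big\|\sum_Xb_{p,\zeta}\,e^{i(p\cdot y+\zeta z-t(\lambda_p^2+\zeta^2))}\Big\|_{L^{2q}([0,1]\times\T^2\times\T_H)}\le K(X)\|b\|_{\ell^2},
\]
where $y\in\T^2=(\R/2\pi\Z)^2$. The same constant serves for every time interval of length one.

\begin{proposition}\label{sums}
If $X$ has diameter $O(L)$, $L\ge1$, and all its $p$ lie in one sector, then $K(X)\lesssim L^\eps$.
\end{proposition}

\begin{proof}
We use the following rule. Let $\ell\gtrsim1$, and let $\Lambda,\Lambda'$ be affine functions on $\R^2$. Suppose that on $X$
\[
\lambda_p^2=\Lambda(p)^2+\Lambda'(p)+O(\ell^2),
\]
and that $(\Lambda(p),\zeta)$ stays in a cube of side $O(L\ell)$. Then
\begin{equation}\label{rule}
K(X)\lesssim L^\eps\max K(X'),
\end{equation}
where $X'$ runs over the subsets of $X$ on which $(\Lambda(p),\zeta)$ stays in a cube of side $\ell$.

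To see this, replace $y$ by $y+\sigma\nabla\Lambda+t\nabla\Lambda'$, with $\sigma\in\R$. This changes neither the norm of the sum nor that of any subsum. For fixed $y$ we obtain, up to a factor of modulus one, an exponential sum in $(\sigma,z,t)$ with spatial frequencies $(\Lambda(p),\zeta)$ and time frequencies $-\Lambda(p)^2-\zeta^2+O(\ell^2)$. Apply \eqref{dec} of Appendix \ref{app:dec}, take the $L^{2q}$ norm in $y$, and use Minkowski's inequality. This gives \eqref{rule}.

Now expand $g$ to first order at $\mu_0$. By \eqref{g} and \eqref{width}, the error at $\mu_p$ is $O(w^3/N^2)$. Thus \eqref{BS} becomes
\[
k-\tfrac14=\frac{\lambda_p}{\pi w(\mu_0)}+g'(\mu_0)\,n+O(w^3/N).
\]
In other words $\lambda_p=\Lambda(p)+O(w^4/N)$, with $\Lambda$ affine and $|\nabla\Lambda|\lesssim w$. Hence $\lambda_p^2=\Lambda(p)^2+O(w^4)$, and \eqref{rule} applies with $\ell=w^2$.

On each resulting set $X'$, the quantities $\lambda_p$, $n=\lambda_p\mu_p$ and $\zeta$ vary by $O(w^2)$. The integer $k=\lambda_pg(\mu_p)+O(1)$ varies by $O(w^2w^{-3}+1)=O(1)$. If the sector is transversal, $X'$ has $O(1)$ elements and we are done.

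If the sector is grazing, we may assume that $k$ is constant on $X'$, while $n\simeq N$ lies in an interval of length $O(N^{2/3})$. Olver's formula \eqref{olver} gives
\[
\lambda_p^2=E(n)+O(1),\qquad E(\nu)=\nu^2P(\alpha_k\nu^{-2/3})^2 .
\]
Since $P(\alpha_kn^{-2/3})=1/\mu_p+O(N^{-2})$ is close to $P(0)=1$, the argument $\alpha_kn^{-2/3}$ is small when $w_*$ is large. Therefore $1\le E''\le3$ and $E'''=O(1/N)$ between the values of $n$ which occur.

If $n$ stays within $O(\ell_0)$ of one such value $n_0$, Taylor's formula shows that \eqref{rule} applies with $\Lambda(p)=(E''(n_0)/2)^{1/2}\,n$ and $\ell^2=\max(1,\ell_0^3/N)$. Starting from $\ell_0=N^{2/3}$, three applications lead successively to $\ell=N^{1/2}$, $N^{1/4}$ and $1$. The final sets have $O(1)$ elements.
\end{proof}

\subsubsection{Extending the eigenfunctions to the plane}

Write $\omega(\varphi)=(\cos\varphi,\sin\varphi)$. Let $W_p(\lambda)=\langle(\lambda-\lambda_p)/w_p\rangle$ if the sector of $p$ is grazing, and $W_p(\lambda)=\langle\lambda-\lambda_p\rangle^2$ if it is transversal.

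\begin{lemma}\label{ext}
On $\D$ one has $\phi_p=\psi_p+\varrho_p$, where $\|\varrho_p\|_{H^{10}(\R^2)}\lesssim\lambda_p^{-10}$ and
\[
\psi_p(x)=\int_0^\infty\!\!\int_0^{2\pi}e^{i\lambda x\cdot\omega(\varphi)}F_p(\lambda)e^{in\varphi}\,\lambda\,d\varphi\,d\lambda .
\]
Here $F_p$ is supported in $[\lambda_p/2,2\lambda_p]$ and satisfies $\int W_p^2|F_p|^2\lambda\,d\lambda\lesssim1$.
\end{lemma}

\begin{proof}
The formula for $\phi_p=R(r)e^{in\theta}$ defines a solution of the Helmholtz equation on $\R^2$, with $R(1)=0$ and $R'(1)^2=\lambda_p^2/\pi$. By Bessel's equation, Sonin's function
\[
R^2+\frac{r^2R'^2}{\lambda_p^2r^2-n^2}
\]
has derivative $-2\lambda_p^2r^3R'^2/(\lambda_p^2r^2-n^2)^2\le0$ for $r\ge1$. Its value at $r=1$ is $w_p^2/\pi$. On the annulus $1\le r\le1+w_p^{-2}$, whose area is $O(w_p^{-2})$, this yields $|R|\lesssim w_p$ and $|R'|\lesssim\lambda_p$. Using the equation again, $|\partial^\gamma\phi_p|\lesssim w_p\lambda_p^{|\gamma|}$ there.

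Let $\chi_p=\chi(w_p^2(r-1))$, where $\chi$ is smooth, equals $1$ on $(-\infty,0]$ and vanishes on $[1,\infty)$. The bounds on $R$ and $R'$, with $w_p^3\lesssim\lambda_p$, give
\begin{equation}\label{one}
\|\chi_p\phi_p\|_{L^2}\lesssim1,\qquad\|(\Delta+\lambda_p^2)(\chi_p\phi_p)\|_{L^2}\lesssim w_p^{-1}(w_p^2\lambda_p+w_p^5)\lesssim\lambda_pw_p .
\end{equation}
For an integer $A\ge1$, the function $(\Delta+\lambda_p^2)^A(\chi_p\phi_p)$ is a combination of products $\partial^\beta\chi_p\,\partial^\gamma\phi_p$ with $|\beta|+|\gamma|=2A$ and $|\gamma|\le A$. Hence
\begin{equation}\label{many}
\|(\Delta+\lambda_p^2)^A(\chi_p\phi_p)\|_{L^2}\lesssim(\lambda_pw_p^2)^A .
\end{equation}
Let $\psi_p$ be the Fourier restriction of $\chi_p\phi_p$ to $\lambda_p/2\le|\xi|\le2\lambda_p$, and $\varrho_p$ the remainder. By rotational symmetry, $\psi_p$ has the stated form. By Plancherel's theorem, the bound on $F_p$ follows from \eqref{one} in the grazing case, and from \eqref{one} and \eqref{many} with $A=2$ in the transversal case. On the spectrum of $\varrho_p$ we have $\big||\xi|^2-\lambda_p^2\big|/(\lambda_pw_p^2)\gtrsim(|\xi|+\lambda_p)^{1/3}$, so \eqref{many} with $A$ large bounds $\varrho_p$.
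\end{proof}

\subsubsection{An inequality at fixed time}

For dyadic $\delta\le1$, cut $\R$ into the dyadic intervals of length $\delta$, and $\T_H$ into $1/\delta$ equal arcs. A \emph{$\delta$-cell} is a product of such pieces. For a function $U$ on a product of these spaces, put
\[
m_Q(U)=\int_Q|U|^2,\qquad\M_\delta^r(U)=\big\|(m_Q(U))_Q\big\|_{\ell^r},
\]
where $Q$ runs over the $\delta$-cells. For dyadic $\delta\le\delta'\le1$ we also need
\[
[U]_{\delta,\delta'}=\Big(\sum_B\Big(\sum_{Q\subset B}m_Q(U)^2\Big)^{q/2}\Big)^{1/q},
\]
where $B$ runs over the $\delta'$-cells. The square roots of these quantities are norms. One has $[U]_{\delta,\delta'}\le\M^2_\delta(U)$, with equality if $q=2$.

Call a smooth function $a(\lambda,\varphi)$ a \emph{symbol} if it is supported in $\{\lambda\ge\frac12,\ |\varphi|\le\frac{3\pi}2\}$ and $|\partial_\lambda^i\partial_\varphi^la|\le C_{i,l}\lambda^{-i}$ for all $i,l$. For $G=G(\sigma,\mu)\in L^2(\R^2)$, define
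\[
T_aG(x)=\iint e^{i\lambda x\cdot\omega(\varphi)}a(\lambda,\varphi)\,\widehat G(\lambda,-\lambda\varphi)\,\lambda\,d\lambda\,d\varphi,\qquad x\in\R^2,
\]
where $\widehat G(\xi)=\iint e^{-i(\sigma\xi_1+\mu\xi_2)}G\,d\sigma\,d\mu$. The maps sending $(\lambda,\varphi)$ to $\lambda\omega(\varphi)$ and to $(\lambda,-\lambda\varphi)$ both have Jacobian of modulus $\lambda$, and are at most two-to-one on the support of $a$. So $T_a$ is bounded on $L^2$.

In the next two statements, $G$ is supported in $|\mu|\le3$ and may take values in a Hilbert space. Constants depend on $a$ only through the $C_{i,l}$.

\begin{proposition}\label{slab}
There holds $\displaystyle\M_\delta^\infty(T_aG)\lesssim\delta^{-\eps}\int\M_\delta^\infty(G(\cdot,\mu))\,d\mu$.
\end{proposition}

\begin{proof}
Denote the integral on the right by $\mathsf M$, let $\eps<\frac12$, and fix a $\delta$-cell $Q$ with centre $x_0$. Decompose $a$ smoothly into symbols $a_N$ supported in $N/2\le\lambda\le2N$, with $N\ge1$ dyadic. The kernel of $T_N=T_{a_N}$ is
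\[
\mathcal K_N(x,\sigma,\mu)=\iint e^{i\lambda(\Psi_x(\varphi)-\sigma)}a_N\,\lambda\,d\lambda\,d\varphi,\qquad\Psi_x(\varphi)=x\cdot\omega(\varphi)+\mu\varphi .
\]

\emph{Localization of the kernel.} Fix $\mu\ne0$ and write $\Psi=\Psi_{x_0}$. Then $e^{i\varphi}\Psi'(\varphi)$ is a nonzero polynomial of degree at most two in $e^{i\varphi}$. Let $\mathcal Z$ consist of $0$ and of all the arguments in $[-3\pi,3\pi]$ of its nonzero roots. It has at most nine elements.

Let $|\varphi|\le\frac{3\pi}2$ and $D=\dist(\varphi,\mathcal Z)\lesssim1$. Every root is at distance $\gtrsim D$ from $e^{i\varphi}$. Factoring the polynomial, we get $|\Psi'(\varphi+\tau)|\lesssim|\Psi'(\varphi)|$ for complex $|\tau|\le D$. Integration and Cauchy's inequalities give
\begin{equation}\label{cauchy}
\dist(\Psi(\varphi),\Psi(\mathcal Z))\lesssim D|\Psi'(\varphi)|,\qquad|\Psi^{(l+1)}(\varphi)|\lesssim D^{-l}|\Psi'(\varphi)|,
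\end{equation}
with constants independent of $x_0$ and $\mu$. Put $\rho=\rho(\sigma,\mu)=\dist(\sigma,\Psi(\mathcal Z))$. We claim that, for a large constant $C_0$ and every $A$,
\begin{equation}\label{kernel}
|\mathcal K_N(x,\sigma,\mu)|\lesssim N^2(N\rho)^{-A}\qquad\text{if }x\in Q,\ \rho\ge C_0\delta .
\end{equation}
Split the integral with a smooth function of $(\Psi_x(\varphi)-\sigma)/\rho$. Where $|\Psi_x-\sigma|\ge\rho/4$, integrate by parts in $\lambda$. Where $|\Psi_x-\sigma|\le\rho/2$, use that $\Psi_x-\Psi$ and all its derivatives are $O(\delta)$. The first inequality of \eqref{cauchy} gives $D|\Psi'|\gtrsim\rho$ there, and consequently
\[
|\Psi_x'|\simeq|\Psi'|\gtrsim\rho,\qquad|\Psi_x^{(l+1)}|\lesssim(|\Psi_x'|/\rho)^l\,|\Psi_x'| .
\]
Thus a $\varphi$-derivative costs $O(|\Psi_x'|/\rho)$, whether it falls on $a_N$, on the cutoff or on $1/\Psi_x'$. Each integration by parts in $\varphi$ gains $(N\rho)^{-1}$, which proves \eqref{kernel}.

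\emph{Frequencies $N\ge1/\delta$.} Write $G=G_1+G_2$, where $G_1$ is the restriction of $G$ to $\{\rho\le C_0\delta^{1-\eps}\}$. For each $\mu$ this set meets $O(\delta^{-\eps})$ cells. By $L^2$ boundedness,
\[
\Big\|\sum_{N\ge1/\delta}T_NG_1\Big\|_{L^2}^2\lesssim\|G_1\|_{L^2}^2\lesssim\delta^{-\eps}\mathsf M .
\]
For $G_2$, use \eqref{kernel}, and the Cauchy--Schwarz inequality on each cell and in $\mu\in[-3,3]$. For $x\in Q$ this gives
\[
|T_NG_2(x)|\lesssim N^2(N\delta^{1-\eps})^{-A}\,\mathsf M^{1/2}\le N^{2-\eps A}\,\mathsf M^{1/2},
\]
which is summable in $N$ for $A$ large.

\emph{Frequencies $N<1/\delta$.} The operators $N^{-|\gamma|}\partial^\gamma T_N$ have the same form as $T_N$. The previous step applies to each of them at the scale $1/N$, where $\mathsf M$ is replaced by at most $(N\delta)^{-1}\mathsf M$. Sobolev's inequality on the $1/N$-cell containing $Q$ gives
\[
m_Q(T_NG)\le\delta^2\sup_Q|T_NG|^2\lesssim\delta^2N^{2+\eps}(N\delta)^{-1}\mathsf M\le N\delta\cdot\delta^{-\eps}\mathsf M .
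\]
The square roots of these bounds sum to $O(\delta^{-\eps/2}\mathsf M^{1/2})$.
\end{proof}

\begin{corollary}\label{fixed}
There holds
\[
[T_aG]_{\delta,\delta'}\lesssim\delta^{-\eps}(\delta'/\delta)^{\frac12-\frac1q}\int\M_\delta^q(G(\cdot,\mu))\,d\mu .
\]
\end{corollary}

\begin{proof}
The integral is the squared norm of $G$ in $L^2_\mu\ell^{2q}L^2$, the innermost norm being taken on cells. We apply the Riesz--Thorin theorem for mixed norms. One endpoint is the $L^2$ bound, $T_a:L^2_\mu\ell^2L^2\to\ell_B^2\ell_Q^2L^2$. For $q=2$, the other is Proposition \ref{slab}, with weight $\frac12$.

For $q=3$, use Proposition \ref{slab} at both scales. With the same $\mathsf M$, the masses of $T_aG$ satisfy
\[
\Big(\sum_{Q\subset B}m_Q^4\Big)^{1/4}\le m_B^{1/4}\sup_Qm_Q^{3/4}\lesssim\delta^{-\eps}(\delta'/\delta)^{1/4}\,\mathsf M .
\]
This bounds the squared norm of $T_a:L^2_\mu\ell^\infty L^2\to\ell_B^\infty\ell_Q^8L^2$. Giving it the weight $\frac23$, we find that $T_a:L^2_\mu\ell^6L^2\to\ell_B^6\ell_Q^4L^2$ has squared norm $O(\delta^{-\eps}(\delta'/\delta)^{1/6})$.
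\end{proof}

\subsection{The main estimate}

\begin{proposition}\label{mass}
Let $f$ have frequency at most $N_0$. Then $e^{it\Delta}f$ has an extension $\tilde u$ to $x\in\R^2$, $z\in\T_H$, such that $U=N_0^{-|\gamma|}\partial^\gamma\tilde u$ satisfies
\[
\big\|\,[U(t)]_{\delta,\delta'}\big\|_{L^q(0,1)}\lesssim\delta^{\frac2q-\eps}\,(\delta'/\delta)^{\frac12-\frac1q}\,\|f\|_{L^2}^2
\]
for every spatial derivative of order $|\gamma|\le3$ and all dyadic $\delta\le\delta'\le1$. The constant is independent of $N_0$.
\end{proposition}

\begin{proof}
By symmetry it is enough to extend the function \eqref{sol}. We do so by replacing $\phi_p$ with $\psi_p+\varrho_p$.

The contribution of $\varrho_p$ to $U$ has the form $\varrho(x)V(t,z)$, with $\|\varrho\|_{L^4}\lesssim\lambda_p^{-10}$ and $\|V(t)\|_{L^2}\lesssim\|c\|_{\ell^2}$. By H\"older's inequality, $\M^2_\delta(\varrho V)\lesssim\delta\lambda_p^{-20}\|c\|^2_{\ell^2}$. Since $\delta\le\delta^{2/q}$ and $\sum\lambda_p^{-10}<\infty$, these contributions are acceptable, and we drop them.

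\emph{Step 1: passing to the variables $(\sigma,\mu)$.} Put
\[
G_p(\sigma,\mu)=\int e^{i\lambda\sigma}\lambda F_p(\lambda)\,1_{|\mu\lambda-n|<1/2}\,d\lambda,\qquad G=\sum_{p,\zeta}c_{p,\zeta}\,e^{-it(\lambda_p^2+\zeta^2)}e^{i\zeta z}G_p .
\]
These functions are supported in $|\mu|\le3$, and
\[
\widehat G_p(\lambda,-\lambda\varphi)=F_p(\lambda)e^{in\varphi}\eta(\varphi),\qquad\eta(\varphi)=2\pi\,\frac{\sin(\varphi/2)}{\varphi/2}.
\]
Choose a smooth $\chi_0$ supported in $|\varphi|\le\frac{3\pi}2$ whose $2\pi$-translates sum to $1$. As $\eta$ does not vanish there, there is a symbol $a$ equal to $\chi_0/\eta$ for $\lambda\ge1$. It satisfies $T_aG_p=\psi_p$ for every $p$.

The derivative $N_0^{-1}\partial_z$ multiplies the $c_{p,\zeta}$ by bounded factors. The derivative $N_0^{-1}\nabla_x$ multiplies $a$ by $i\lambda\omega(\varphi)/N_0$, which we may cut off smoothly beyond $\lambda=2N_0$. So in every case $U=T_aG$, with uniform symbol bounds and with $G$ of the above form.

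Apply Corollary \ref{fixed} at each time. On the cylinder, apply it for each arc $Z$ of $\T_H$ to functions with values in $L^2(Z)$, and take the $\ell^2$ norm in $Z$. By Minkowski's inequality, it remains to prove
\begin{equation}\label{goal}
\int\big\|\M_\delta^q(G(t,\mu))\big\|_{L^q(0,1)}\,d\mu\lesssim\delta^{\frac2q-\eps}\|c\|_{\ell^2}^2,
\end{equation}
where the cells are now those of the $d-1$ variables $(\sigma,z)$.

\emph{Step 2: localizing the frequency.} Fix $\mu$ and let $L=1/\delta$. Cut the space of frequencies $(\lambda,\zeta)$ dual to $(\sigma,z)$ into cubes $I$ of side $L$, and write $G=\sum G_I$ accordingly. For each cell $J$, take $\Phi_J\ge1_J$ with spectrum in a ball of radius $L$ about $0$, bounded and rapidly decreasing away from $J$ at the scale $\delta$. By orthogonality,
\[
m_J(G)\le\|\Phi_JG\|_{L^2}^2\lesssim\sum_I\|\Phi_JG_I\|_{L^2}^2 .
\]
Since $(d-1)(q-1)=2$, H\"older's inequality gives $\|\Phi_JG_I\|_{L^2}^{2q}\lesssim\delta^2\int\Phi_J^2|G_I|^{2q}$. Also $\sum_J\Phi_J^2\lesssim1$. Hence
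\begin{equation}\label{step2}
\big\|\M_\delta^q(G(t,\mu))\big\|_{L^q(0,1)}\lesssim\delta^{2/q}\sum_I\|G_I\|_{2q}^2,
\end{equation}
where $\|\cdot\|_{2q}$ is the norm in $(t,\sigma,z)\in[0,1]\times\R\times\T_H$.

\emph{Step 3: one sector.} Split $G_I$ according to the sector of $p$. For a transversal sector, split further by restricting each $F_p$ to $\lambda-\lambda_p\in[h,h+1)$, $h\in\Z$. Each of the resulting \emph{pieces} has the form
\[
\Gamma=\sum_{(p,\zeta)\in X}c_{p,\zeta}\,e^{-it(\lambda_p^2+\zeta^2)}e^{i\zeta z}\,\Gamma_p(\sigma),\qquad\Gamma_p\ne0 .
\]
There are $v,v_0\in\R^2$, depending on the piece, with $|v|\simeq1$ and
\begin{equation}\label{align}
|\lambda v+v_0-p|\lesssim1\qquad\text{on the support of }\widehat\Gamma_p .
\end{equation}
In the transversal case this is Lemma \ref{line}, with $v_0=-hv$. In the grazing case we have $n=\mu\lambda+O(1)$ and $n\simeq\lambda$ on the support, with $n$ large. This forces $\mu\simeq1$, and we multiply the vector of Lemma \ref{line} by $\mu$ and take $v_0=0$. By \eqref{align}, the set $X$ has diameter $O(L)$, and each $\widehat\Gamma_p$ is supported in an interval of length $O(1)$.

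The norm of $\Gamma$ is unchanged if $\sigma$ is replaced by $\sigma+v\cdot y$, so we may average over $y\in[0,2\pi]^2$. Expanding $e^{i(\lambda v+v_0-p)\cdot y}$ in a power series, we get
\[
\Gamma_p(\sigma+v\cdot y)=e^{i(p-v_0)\cdot y}\sum_{\beta\in\mathbb N^2}\frac{y^\beta}{\beta!}\,\Gamma_{p,\beta}(\sigma),\qquad\|\Gamma_{p,\beta}\|_{L^{2q}}\lesssim C^{|\beta|}\|\Gamma_p\|_{L^2},
\]
by \eqref{align} and Bernstein's inequality. For each $\beta$ and $\sigma$, apply Proposition \ref{sums} in the variables $(t,y,z)$. Then take the $L^{2q}$ norm in $\sigma$, use Minkowski's inequality and sum over $\beta$. The result is
\begin{equation}\label{piece}
\|\Gamma\|_{2q}^2\lesssim L^\eps\sum_X|c_{p,\zeta}|^2\,\|\Gamma_p\|_{L^2}^2 .
\end{equation}

\emph{Step 4: summing over the caustics.} Let $\bar\mu$ be the point of $[0,1]$ closest to $\mu$. For the sector $\Sigma_{N,j}$, put
\[
Y_{N,j}=1+\min\big(j,\,|j-Ng(\bar\mu)|\big).
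\]
Give a piece the weight $Y=Y_{N,j}$ in the grazing case, and $Y=Y_{N,j}\langle h\rangle$ in the transversal case. Only $O(\log 2L)$ values of $N$ contribute to a given $G_I$. Therefore $\sum Y^{-2}\lesssim\log2L$, and
\begin{equation}\label{CS}
\|G_I\|_{2q}^2\lesssim\log(2L)\sum_{\text{pieces}}Y^2\,\|\Gamma\|_{2q}^2 .
\end{equation}

We claim that $Y\lesssim W_p(\lambda)$ on the support of $\widehat\Gamma_p$. There $|\mu\lambda-\mu_p\lambda_p|<\frac12$ and $\lambda\simeq N$, so that
\[
\Theta:=N|\bar\mu-\mu_p|/w_p\lesssim\langle(\lambda-\lambda_p)/w_p\rangle .
\]
If $|\bar\mu-\mu_p|\ge w_p^{-2}$, then $\Theta\ge Nw_p^{-3}\simeq j$. Otherwise $|g'|\lesssim1/w_p$ between $\bar\mu$ and $\mu_p$, and $|j-Ng(\bar\mu)|\lesssim1+\Theta$. In both cases $Y_{N,j}\lesssim1+\Theta$. As $\langle h\rangle\simeq\langle\lambda-\lambda_p\rangle$ in the transversal case, the claim follows.

Combining this with \eqref{piece}, \eqref{CS} and Plancherel's theorem,
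\[
\sum_I\|G_I\|_{2q}^2\lesssim L^\eps\sum_{p,\zeta}|c_{p,\zeta}|^2\int W_p^2\,|F_p|^2\,\lambda^2\,1_{|\mu\lambda-n|<1/2}\,d\lambda .
\]
Integration in $\mu$ replaces the indicator by $1/\lambda$. Lemma \ref{ext} and \eqref{step2} then give \eqref{goal}.
\end{proof}

\section{Proof of Theorem \ref{multi}}

We may assume that the $N_i$ are dyadic, that $N_1\ge\dots\ge N_\kappa$, and that $\|f_i\|_{L^2}=1$. Let $U_i=D_i\tilde u_i$, where $\tilde u_i$ is the extension of $e^{it\Delta}f_i$ given by Proposition \ref{mass}. On a $1/N_i$-cell $Q$, Sobolev's inequality reads
\begin{equation}\label{sob}
\sup_Q|U_i|^2\lesssim N_i^d\sum_{|\gamma|\le2}m_Q(U_i^\gamma),\qquad U_i^\gamma=N_i^{-|\gamma|}\partial^\gamma U_i .
\end{equation}
Proposition \ref{mass} applies to each $U_i^\gamma$. We leave the finite sums over $\gamma$ implicit.

\subsection{The cubic case on the cylinder}

Here $q=2$. Take $\delta=1/N_1$. By \eqref{sob} and the Cauchy--Schwarz inequality,
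\[
\int_0^1\!\!\int_\Cy|U_0U_1|^2\lesssim\delta^{-3}\int_0^1\sum_Qm_Q(U_0)\,m_Q(U_1^\gamma)\,dt\le\delta^{-3}\int_0^1[U_0]_{\delta,\delta}\,[U_1^\gamma]_{\delta,\delta}\,dt .
\]
By Proposition \ref{mass}, this is $O(\delta^{-3}\delta^{2-\eps})=O(N_1^{1+\eps})$, which is \eqref{eq:multi} for $\kappa=1$.

\subsection{The quintic case on the disk}

Here $q=3$. Take $\delta=1/N_1$ and $\delta'=1/N_2$. By \eqref{sob}, H\"older's inequality and Proposition \ref{mass},
\begin{align*}
\int_0^1\!\!\int_\D|U_0U_1U_2|^2&\lesssim(\delta\delta')^{-2}\int_0^1\sum_Bm_B(U_2^{\gamma'})\sum_{Q\subset B}m_Q(U_0)\,m_Q(U_1^\gamma)\,dt\\
&\le(\delta\delta')^{-2}\int_0^1[U_2^{\gamma'}]_{\delta',\delta'}\,[U_0]_{\delta,\delta'}\,[U_1^\gamma]_{\delta,\delta'}\,dt\\
&\lesssim\delta^{-\eps}(\delta\delta')^{-2}\,\delta'^{\,2/3}\big(\delta^{1/2}\delta'^{\,1/6}\big)^2=N_1^{1+\eps}N_2 .
\end{align*}
This is \eqref{eq:multi} for $\kappa=2$.

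\subsection{Higher powers}

Elliptic regularity and the Gagliardo--Nirenberg inequality, on $\D$ or on $\D\times\T_H$, give
\begin{equation}\label{sup}
\|D_ie^{it\Delta}f_i\|_{L^\infty(\Omega)}\lesssim N_i^{d/2}\|f_i\|_{L^2}.
\end{equation}
We use this for all the remaining factors. Up to $N_1^\eps$, the resulting bound is $(N_1\cdots N_\kappa)^{d/2}$ multiplied by $N_1^{-1}$ on the cylinder, and by $(N_1N_2)^{-1/2}$ on the disk. Because the $N_i$ are ordered, either factor is at most $(N_1\cdots N_\kappa)^{-1/\kappa}$. This proves Theorem \ref{multi}. \qed

\section{The nonlinear equation}

\subsection{The case $s>s_c$}

Let $X^{s,b}$ be the Bourgain space, with norm $\|e^{-it\Delta}v\|_{H^b(\R;H^s)}$, and let $X_T^{s,b}$ be its restriction to $[-T,T]$. Fix $s_c<s'<s''\le s<2$. All time integrals below are over $[-1,1]$.

For $b>\frac12$, an element of $X^{0,b}$ can be written $v=\int e^{it\tau}e^{it\Delta}f_\tau\,d\tau$, with $\int\|f_\tau\|_{L^2}d\tau\lesssim\|v\|_{X^{0,b}}$. If the $v_i$ have frequency at most $N_i$, Theorem \ref{multi} therefore gives
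\begin{equation}\label{xsb}
\Big\|\prod_{i=0}^\kappa D_iv_i\Big\|_{L^2}\lesssim(N_1\cdots N_\kappa)^{s_0}\,\|v_0\|_{X^{0,b_0}}\prod_{i=1}^\kappa\|v_i\|_{X^{0,b}}
\end{equation}
for any $s_0>s_c$ and $b_0>\frac12$. By \eqref{sup}, the same inequality holds with $s_0=\frac d2$ and $b_0=0$. Interpolating in $v_0$, we find $b'\in(0,\frac12)$ such that \eqref{xsb} holds with $(s_0,b_0)=(s',b')$ for every $b>\frac12$. Fix $b\in(\frac12,1-b')$.

Now let $v_0,\dots,v_{2\kappa+1}$ have spectra in dyadic intervals $(N_i/2,N_i]$, labelled so that $N_1=\max_{i\ge1}N_i$. Complex conjugations play no role and are omitted. We claim that
\begin{equation}\label{form}
\Big|\iint v_0\cdots v_{2\kappa+1}\Big|\lesssim\min\Big(1,\frac{N_1^2}{N_0^2}\Big)\prod_{i\ge2}N_i^{s'}\ \|v_0\|_{X^{0,b'}}\prod_{i\ge1}\|v_i\|_{X^{0,b}} .
\end{equation}
Divide the factors into two groups of $\kappa+1$, led by $v_0$ and $v_1$. The Cauchy--Schwarz inequality and \eqref{xsb} give \eqref{form} with the minimum replaced by $1$. Next, all the factors vanish on $\partial\Omega$, so by Green's formula the integral equals $\iint(\Delta^{-1}v_0)\,\Delta(v_1\cdots v_{2\kappa+1})$. In the Leibniz expansion, either one $v_i$ is replaced by $\Delta v_i$, which has the same spectrum, or two of them are replaced by first derivatives. The same argument then gives the factor $N_1^2/N_0^2$.

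Since $0<s<2$, the kernel $(N_0/N_1)^s\min(1,N_1^2/N_0^2)$ satisfies Schur's test. The other dyadic sums converge because $s'<s''$. By duality we obtain, without any spectral restriction,
\begin{equation}\label{tame}
\|v_1\cdots v_{2\kappa+1}\|_{X_1^{s,-b'}}\lesssim\sum_i\|v_i\|_{X^{s,b}}\prod_{l\ne i}\|v_l\|_{X^{s'',b}} .
\end{equation}
For $T\le1$, the Duhamel operator maps $X_T^{s,-b'}$ to $X_T^{s,b}$ with norm $O(T^{1-b-b'})$, see \cite[\S2]{BGT05a}. This is a statement about the time variable only. With \eqref{tame}, it shows that the integral form of \eqref{nls} is a contraction on a ball of $X_T^{s,b}$, for $T$ small in terms of $\|f\|_{H^s}$. The same estimates on short intervals give uniqueness in $X_T^{s,b}$. The contraction is a bounded polynomial map, so its fixed point is a Lipschitz and smooth function of $f$. This proves the first part of Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{global}]
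The Galerkin truncations of \eqref{nls} satisfy the same estimates, so they converge to the solution in $X_T^{1,b}$. They conserve $\frac12\int|\nabla u|^2+\frac14\int|u|^4$, and hence so does $u$. Taking $s''=1$ in \eqref{tame}, the $H^s$ regularity persists for a time which depends only on the $H^1$ norm. The local result can therefore be iterated indefinitely.
\end{proof}

\subsection{The case $s<s_c$}

Let $f\in C_c^\infty(\Omega)$. Up to a nonzero constant, the derivative of order $2\kappa+1$ of the flow at $0$ in the direction $f$ is
\[
\mathcal A(f)(t)=\int_0^te^{i(t-t')\Delta}\big(|e^{it'\Delta}f|^{2\kappa}e^{it'\Delta}f\big)\,dt' .
\]
An extension of class $C^{2\kappa+1}$ would thus imply $\|\mathcal A(f)(t)\|_{H^s}\lesssim\|f\|_{H^s}^{2\kappa+1}$ for $0\le t\le T$.

Take $x_0\in\Omega$, a nonzero $\chi\in C_c^\infty(\R^d)$, and $f=(\Delta\chi)(N(\cdot-x_0))$ with $N$ large. Then $\|f\|_{L^2}\simeq N^{-d/2}$, and $\|f\|_{H^r}\lesssim N^{r-d/2}$ for $|r|\le2$. Let $t_N=\tau N^{-2}$, with $\tau>0$ a small constant. For $0\le t\le t_N$,
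\[
\|e^{it\Delta}f-f\|_{L^2}\le t\|\Delta f\|_{L^2}\le\tfrac12\|f\|_{L^2}.
\]
H\"older's inequality on the support of $f$ then gives
\[
\big(\mathcal A(f)(t_N),\,e^{it_N\Delta}f\big)_{L^2}=\int_0^{t_N}\!\!\int_\Omega|e^{it\Delta}f|^{2\kappa+2}\gtrsim N^{-d-2}.
\]
Dividing by $\|f\|_{H^{-s}}$, we find $\|\mathcal A(f)(t_N)\|_{H^s}\gtrsim N^{2\kappa(s_c-s)}\|f\|_{H^s}^{2\kappa+1}$. Letting $N\to\infty$ completes the proof of Theorem \ref{main}. The same example shows that the exponent $s_c$ in \eqref{eq:multi} cannot be lowered. \qed

\appendix

\section{Zeros of Bessel functions}\label{app:bessel}

Let $\theta_n$ be the continuous argument of $J_n+iY_n$ on $(0,\infty)$ with $\theta_n(0+)=-\frac\pi2$. Then $\theta_n(\lambda_p)=\pi(k-\frac12)$. Filonov, Levitin, Polterovich and Sher \cite{FLPS} prove that, for $\lambda>n\ge0$,
\[
0<\pi\lambda\,g(n/\lambda)-\frac\pi4-\theta_n(\lambda)<\frac{3\lambda^2+2n^2}{24(\lambda^2-n^2)^{3/2}} .
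\]
At $\lambda=\lambda_p$ this implies \eqref{BS}.

Let $-\alpha_k$ be the $k$th zero of the Airy function. By Olver's expansion \cite{Ol}, there is a smooth, strictly increasing function $P$ on $[0,\infty)$, with $P(0)=1$, such that
\begin{equation}\label{olver}
\lambda_{(n,k)}=n\,P(\alpha_kn^{-2/3})+O(1/n)
\end{equation}
as $n\to\infty$, uniformly in $k\ge1$.

\section{Decoupling}\label{app:dec}

After a Galilean transformation and a rescaling, \cite[Theorem 1.1]{BD} for the paraboloid of $\R^d$ and the exponent $2q=\frac{2(d+1)}{d-1}$ reads as follows. Let $S\subset\R^{d-1}$ be a cube of side $O(L\ell)$, tiled by cubes $S'$ of side $\ell$. Let $F$ have spectrum in $\{(\xi,\tau):\xi\in S,\ |\tau+|\xi|^2|\le C\ell^2\}$, and let $F_{S'}$ be its Fourier restriction to $\xi\in S'$. Then
\[
\|F\|_{L^{2q}(\R^d)}\lesssim L^\eps\Big(\sum_{S'}\|F_{S'}\|_{L^{2q}(\R^d)}^2\Big)^{1/2}.
\]

Suppose now that $\ell\gtrsim1$ and that $F(x',t)$ is a finite exponential sum with frequencies in this set. Choose the tiling so that no frequency lies on the boundary of a cube. Fix a Schwartz function $\psi$ with spectrum in $[-1,1]$ and $\psi\ge1$ on $[0,1]$, and a nonzero Schwartz function $\psi_1$ on $\R^{d-1}$ with compact spectrum. Apply the theorem to $\psi(t)\psi_1(x'/A)F$, and let $A\to\infty$. Writing $\|F\|_\#^{2q}$ for the mean value over $x'\in\R^{d-1}$ of $\int|F|^{2q}dt$, we obtain
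\begin{equation}\label{dec}
\|1_{[0,1]}(t)F\|_\#\lesssim L^\eps\Big(\sum_{S'}\|\psi(t)F_{S'}\|_\#^2\Big)^{1/2}.
\end{equation}

\end{document}
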